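\documentclass[10pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb R}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\LIP}{LIP}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On Loewner Uniformization Above the Conformal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact, doubling, annularly linearly connected metric space of Nagata dimension one is quasisymmetric to a Loewner space of Hausdorff dimension $p$, for every $p$ larger than its conformal dimension. This applies to the Sierpi\'nski carpet, to the Menger sponge, and to every hyperbolic group boundary homeomorphic to one of them. The new measure is doubling and supports a Poincar\'e inequality. It satisfies the lower bound of Ahlfors $p$-regularity everywhere, and the upper bound in an integral sense, up to a sharp exponent. The construction uses the duality between the moduli of paths and of cuts at every scale.
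\end{abstract}

\maketitle

\section{Introduction}

In a planar quadrilateral, the two families of curves that join opposite sides have reciprocal $2$-moduli \cite{AB}. In metric geometry, the main use of this duality is uniformization. Rajala \cite{Raj} proved that a metric plane of locally finite area is quasiconformal to a planar domain if its moduli are reciprocal up to a constant and its points have zero capacity. The new coordinates are an extremal function and its conjugate. One of the two required inequalities always holds \cite{RR}. Eriksson-Bique and Poggi-Corradini \cite{EP} found its sharp form, and proved it in every compact metric space of finite $\mathcal H^N$-measure, for any real $N\ge1$:
\begin{equation}\label{eq:EP}
(\Mod_p\Gamma(E,F))^{1/p}\,(\Mod_{p'}\Sigma_H(E,F))^{1/p'}\ge \frac{v_N}{2v_{N-1}}.
\end{equation}
Here $\Gamma(E,F)$ consists of the curves joining two disjoint continua, $\Sigma_H(E,F)$ consists of the surfaces separating them, $p'$ is the dual exponent, and $v_N$ is the volume of the unit $N$-ball. If the first factor vanishes, the assertion is that the second is infinite. Two-sided bounds hold for doubling measures with a $1$-Poincar\'e inequality \cite{JL,LR}, and on finite graphs the product equals one \cite{ACFP}.

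On a fractal such as the standard Sierpi\'nski carpet, it is the degenerate alternative that occurs: the nonconstant curves have modulus zero (see \cite{MS}). The uniformization problem for such a space is to change the metric quasisymmetrically, and to choose a measure, so that modulus becomes nondegenerate. Following Heinonen and Koskela \cite{HK}, a metric measure space of Hausdorff dimension $p>1$ is a \emph{Loewner space} if $\Mod_p\Gamma(E,F)$ is bounded below by a positive decreasing function of $\dist(E,F)/\min(\diam E,\diam F)$, for all disjoint nondegenerate continua $E,F$. Many authors add Ahlfors regularity to this definition. We do not.

The relevant invariant is the \emph{conformal dimension} $\Cdim X$, the infimum of the Assouad dimensions of the metrics quasisymmetric to the given one. For doubling continua it equals the Ahlfors regular conformal dimension \cite[Chapter 14]{Hei}. An Ahlfors regular Loewner space must attain this infimum \cite{Tys}. Attainment problems were posed in \cite{BK,Kle}, and attainment is now known to fail for many self-similar spaces \cite{AE1,AE2,AER}. There are also many constructions of non-smooth spaces with a Poincar\'e inequality \cite{Laa,CK2,KS,CE,EL}. In these the metric is designed together with the measure, and the quasisymmetry class is not given in advance. We are not aware of an earlier published proof that the standard carpet or the Menger sponge is quasisymmetric to any doubling measure space with a Poincar\'e inequality.

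We show that, for one-dimensional spaces, uniformization is possible in \emph{every} dimension above the conformal dimension. Let $(X,d)$ be a compact doubling metric space with more than one point. We assume that there is $\lambda\ge2$ with the following properties.
\begin{enumerate}
\item[(A1)] Any two points $x,y$ lie on a curve of diameter at most $\lambda d(x,y)$.
\item[(A2)] Any two points of $\{r\le d(\cdot,z)\le 2r\}$ lie on a curve in $\{r/\lambda\le d(\cdot,z)\le\lambda r\}$, for all $z\in X$ and $r>0$.
\item[(A3)] For each $s>0$, the space is covered by two families of sets of diameter at most $\lambda s$, such that distinct members of the same family are at distance at least $s$.
\end{enumerate}
The first two say that $X$ is \emph{annularly linearly connected}, a quantitative way of excluding local cut points \cite{Mac}. The third says that $X$ has \emph{Nagata dimension one} \cite{LS}.

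\begin{theorem}\label{thm:main}
Let $X$ be a compact doubling metric space satisfying {\rm(A1)--(A3)}. Let $p>\Cdim X$, $q>1$ and $0<t<1/(p-1)$. Then there are a geodesic metric $\theta$, quasisymmetric to $d$, and a doubling measure $\mu$, such that $(X,\theta,\mu)$ supports a $q$-Poincar\'e inequality and the density $\Theta(x,r)=\mu(B_\theta(x,r))/r^p$ satisfies
\begin{equation}\label{eq:density}
\inf_{x,r}\Theta(x,r)>0,\qquad \sup_r\int_X\Theta(x,r)^t\,d\mu(x)<\infty,
\end{equation}
where $0<r\le\diam_\theta X$. In particular, $(X,\theta,\mu)$ is a Loewner space of Hausdorff dimension $p$.
\end{theorem}

For the classical examples, this determines the possible dimensions of a Loewner uniformization, apart from one endpoint.

\begin{corollary}\label{cor:examples}
Let $X$ be the standard Sierpi\'nski carpet, the Menger sponge, or a hyperbolic group boundary homeomorphic to one of them, with a visual metric. Then $X$ is quasisymmetric to a Loewner space of Hausdorff dimension $p$ for every $p>\Cdim X$, and for no $p<\Cdim X$.
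\end{corollary}

\noindent\textbf{Sharpness:} The threshold $1/(p-1)$ in Theorem \ref{thm:main} is optimal for every $X$. This follows from a variant of Tyson's argument \cite{Tys}. Let $p>\Cdim X$ and $1<q<p$. Suppose that $\theta$ is quasisymmetric to $d$, that $\mu$ is doubling, and that the $q$-Poincar\'e inequality holds. We may assume that $d$ has Assouad dimension less than $p$.

Let $B_i$ be the $\theta$-balls of radius $r$ centered on a maximal $r$-separated set. They contain disjoint $d$-balls of radii comparable to $\diam_dB_i$. Hence $\sum_i(\diam_dB_i)^p\to0$ as $r\to0$. For small $r$, a fixed multiple of $r^{-1}\sum_i(\diam_dB_i)1_{2B_i}$ is admissible for the curves joining two fixed disjoint closed balls, and these curves have positive $q$-modulus. By H\"older's inequality,
\[
1\lesssim\sum_i(\diam_dB_i)^q\,\frac{\mu(B_i)}{r^q}
\lesssim\Big(\sum_i(\diam_dB_i)^p\Big)^{q/p}\Big(\int_X\Theta(x,r)^{\frac q{p-q}}\,d\mu\Big)^{1-q/p}.
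\]
So the last integral tends to infinity. Letting $q\to1$, we see that Theorem \ref{thm:main} fails for every $t>1/(p-1)$.

\medskip

A variant of the construction controls the dimension uniformly over all scales. It shows that restricting to spaces with a Poincar\'e inequality does not change the infimum defining $\Cdim X$.

\begin{theorem}\label{thm:homogeneous}
Let $X,p,q$ be as in Theorem \ref{thm:main}. There are a geodesic metric $\theta$, quasisymmetric to $d$, a measure $\mu$ and $c>0$ such that $(X,\theta,\mu)$ supports a $q$-Poincar\'e inequality and
\begin{equation}\label{eq:homogeneous}
\frac{\mu(B_\theta(x,r))}{\mu(B_\theta(x,R))}\ge c\Big(\frac rR\Big)^p\qquad\text{for all }x\in X,\ 0<r\le R.
\end{equation}
In particular, $\theta$ has Assouad dimension at most $p$. Both here and in Theorem \ref{thm:main}, the space can be taken to have analytic dimension one in the sense of Cheeger \cite{Che}, and to embed bi-Lipschitzly in $L^1$.
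\end{theorem}

The proofs start from Rajala's idea of building coordinates from an extremal function and its conjugate. Outside the plane, the conjugate of a potential $u$ is a flow $T$. We construct pairs $(u,T)$ on finer and finer graphs. Then we take $|du|$ as the length of an edge and $T\,du$ as its mass. Kirchhoff's laws preserve length and mass from one scale to the next. Above the conformal dimension the modulus of paths is small, so by duality the modulus of cuts is large. This gives the lower bound on mass.

The difficulty is that extremal potentials and flows can vanish on large sets, which would destroy both quasisymmetry and doubling. We overcome this in Theorem \ref{thm:refine}, by spreading the flow along short cycles without creating directed cycles.

Several ideas have precedents. The graphs are a quantitative version of Bing's partitions \cite{Bing}. The spreading lemma is related to ear decompositions and $st$-numberings \cite{LEC}. Lifting flows through a sequence of graphs is in the spirit of \cite{CK2,KS}. Energy measures were proposed as uniformizing measures in \cite{KM,MS}, and \cite{KM} contains an analogous approximate uniformization theorem for diffusions.

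\section{Preliminaries}

The $q$-Poincar\'e inequality states that, for some $A\ge1$,
\begin{equation}\label{eq:PI}
\fint_B|f-f_B|\,d\mu\le A\diam(B)\Big(\fint_{AB}g^q\,d\mu\Big)^{1/q}
\end{equation}
for every ball $B$, every Lipschitz function $f$ and every upper gradient $g$ of $f$. For complete spaces with a doubling measure, this is equivalent to the other usual formulations \cite{Kei}. We refer to \cite{Hei} for quasisymmetric maps, upper gradients and modulus.

Conditions (A1)--(A3) are quasisymmetrically invariant \cite{Mac,LS}. We may therefore assume from now on that, for some $\alpha<p$, every $\delta s$-separated subset of a $d$-ball of radius $s$ has at most $C\delta^{-\alpha}$ points when $\delta\le1$. The letter $C$ always denotes constants that depend only on $(X,d)$, $\alpha$ and $p$.

For a graph $G$, we write $|G|$ for the corresponding metric graph with edges of length one. Cycles are always simple.

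\begin{lemma}\label{lem:graphs}
There is $L\ge1$ such that, for every $0<s\le\diam X/L$, there are a finite $2$-connected simple graph $G$ with vertex set $V\subset X$ and a continuous surjection $\pi:X\to|G|$ with the following properties.
\begin{enumerate}
\item[(G1)] The set $V$ is $s/L$-separated, $\pi(v)=v$ for $v\in V$, and $d(x,v)\le Ls$ whenever $\pi(x)$ lies on an edge at $v$.
\item[(G2)] If $d(x,y)\le s/L$, then $\dist(\pi(x),\pi(y))\le Ld(x,y)/s$.
\item[(G3)] The set $\pi^{-1}(B(v,\tau))$ is connected for all $v\in V$ and $0<\tau<1$.
\item[(G4)] Any two edges with a common vertex lie on a cycle of length at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the vertices.} Take the two families of (A3) at scale $10s$. For a member $U$ of the first family and $\tau\in[s,2s]$, consider the components of the open $\tau$-neighborhood of $U$ that meet $U$. Each contains a ball of radius $s/\lambda$. Their number is therefore at most $C$, and it is nonincreasing in $\tau$. So it is constant on some interval $[\tau_U,\tau_U+10\lambda a]\subset[s,2s]$, where $a=s/C$ does not depend on $U$. Let $\mathcal P$ consist of these components for $\tau=\tau_U$, over all $U$. By (A1), distinct members of $\mathcal P$ are at distance at least $10a$.

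For $P\in\mathcal P$ put
\[
\psi_P(x)=\inf_\gamma\max_\gamma\dist(\cdot,P),
\]
where $\gamma$ runs over the curves from $P$ to $x$. This function is $\lambda$-Lipschitz and at least $\dist(\cdot,P)$, and the sets $\{\psi_P<\tau\}$ are connected. For $\tau\in[0,a]$, each component of $\{\tau<\psi_P<4a\}$ that meets $\{\psi_P=2a\}$ contains a ball of radius $a/\lambda^2$. The number of such components is bounded and nondecreasing in $\tau$. So it is constant on some interval $[\tau_P,\tau_P+a']\subset[0,a]$, where $a'=s/C$. For $\tau\in[0,1]$ set
\[
Z=\{\psi_P\ge2a\text{ for all }P\},\qquad \Omega_\tau=\{\psi_P>\tau_P+\tau a'\text{ for all }P\}.
\]

Suppose a curve in $\Omega_0$ joins two points of $Z$. Only finitely many of its excursions from $Z$ leave $\Omega_1$. Each of them lies in a single set $\{\psi_P<2a\}$, so by the choice of $\tau_P$ it can be replaced by a curve in $\Omega_1$. Let $\mathcal Q$ be the set of components of $\Omega_0$ that meet $Z$. It follows that each $Q\in\mathcal Q$ contains exactly one component $Q_\tau$ of $\Omega_\tau$ that meets $Z$. Also $\diam Q\le Cs$, since $Q$ lies in a single member of the second family.

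The vertex set is $\mathcal P\cup\mathcal Q$. We represent each $P$ by one of its points, and each $Q$ by a point of $Q\cap Z$. These points are $a/\lambda^2$-separated.

\smallskip
\textbf{Step 2: the map.} Let $\sigma(x)$ be the supremum of those $\tau$ for which $x$ lies in some $Q_\tau$, and let $\sigma(x)=0$ if there are none. If $\sigma(x)=1$, let $\pi(x)$ be the vertex $Q$ containing $x$. Otherwise $\psi_P(x)<2a$ for a unique $P$. If $\sigma(x)=0$, put $\pi(x)=P$. If $0<\sigma(x)<1$ and $x\in Q$, declare $PQ$ to be an edge, and let $\pi(x)$ be its point at distance $\sigma(x)$ from $P$.

Property (G1) is clear. If $x\in Q_\tau$ and $\tau'=\lambda^2d(x,y)/a'\le\tau$, then $y\in Q_{\tau-\tau'}$ by (A1). This gives (G2).

The preimage of $B(Q,\tau)$ is an increasing union of sets $Q_{\tau'}$, so it is connected. The preimage of $B(P,\tau)$ is $\{\psi_P<2a,\ \sigma<\tau\}$, and it contains the connected set $\{\psi_P<\tau_P+\tau a'\}$. Given $x$ in this preimage, choose $\tau'\in(\sigma(x),\tau)$ and a curve in $\{\psi_P<2a\}$ from $x$ to $P$. Until this curve reaches $\{\psi_P\le\tau_P+\tau'a'\}$, it stays in a component of $\Omega_{\tau'}$ that misses $Z$, where $\sigma\le\tau'$. This proves (G3). It follows that $\pi$ is onto and that the graph is connected.

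\smallskip
\textbf{Step 3: removing dead ends.} Let $L_0$ be the constant obtained so far, and put $R=2\lambda L_0s$. We may assume that $\diam X\ge10R$.

Fix a vertex $v$. Every component of $G-v$ contains a neighbor of $v$. If the component leaves $B(v,R)$, then this neighbor is joined within it, by a path of bounded length, to a vertex in $\{R\le d(\cdot,v)\le2R\}$. By (A2) and (G1), any two vertices in that annulus are joined by a curve whose image under $\pi$ avoids $v$ and meets boundedly many edges. Hence exactly one component of $G-v$ leaves $B(v,R)$. Moreover, any two neighbors of $v$ in this large component are joined in $G-v$ by a path of bounded length.

Let $Y_v$ be the union of the other components. If $v\in Y_{v'}$, then $v'$ and the large component of $G-v'$ lie in the large component of $G-v$, so $Y_v\subsetneq Y_{v'}$. Also, if $Y_v$ meets $Y_{v'}$ and $v\ne v'$, then $v\in Y_{v'}$ or $v'\in Y_v$; to see this, follow a path from a common vertex to a distant one. Let $V$ be the set of vertices lying in no $Y_v$. Then the sets $Y_v$, $v\in V$, partition the remaining vertices.

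A simple path between vertices of $V$ enters no $Y_v$. So the graph induced on $V$ is connected and satisfies (G4), and hence it is $2$-connected. Compose $\pi$ with the retraction that collapses $Y_v$ and its incident edges to $v$, for each $v\in V$. Properties (G1) and (G2) persist with a larger constant. The new preimage of $B(v,\tau)$ is the union of the old one and the old preimages of $B(y,1-\tau/2)$, $y\in Y_v$. This union is connected.
\end{proof}

We will use two consequences without comment. First, the degrees are bounded, and vertices at distance at most $As$ are at graph distance bounded in terms of $A$. This follows by projecting a curve from (A1). Second, if $F\subset X$ is connected, then the edges meeting $\pi(F)$ form a connected subgraph. This subgraph contains $V\cap F$ and its vertices lie within $Ls$ of $F$.

Now let $G,\pi$ be given at scale $s$, and let $G'$ be the graph at scale $\delta s$, with vertex set $V'$. We say that $x\in V'$ \emph{lies over} a subset of $|G|$ if $\pi(x)$ belongs to that subset.

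\begin{lemma}\label{lem:decomposition}
If $\delta$ is small enough, then $V'$ can be partitioned into connected sets $A_v$, one for each vertex of $G$, and sets $M_e$, one for each edge, with the following properties. Let $S_e$ be the set of edges of $G'$ with an end in $M_e$.
\begin{enumerate}
\item[(a)] The set $M_e$ lies over the middle half of $e$. The set $A_v$ lies over $\overline B(v,3/4)$ and contains all vertices over $B(v,1/4)$. It has a nonempty connected subset $A_v^\circ$ that lies over $B(v,1/8)$ and contains all vertices over $B(v,1/10)$.
\item[(b)] Every edge of $G'$ lies inside one $A_v$ or belongs to exactly one $S_e$. For $e=vv'$, the edges of $S_e$ have their ends in $A_v\cup M_e\cup A_{v'}$. Distinct sets $A_v$ are at graph distance at least $1/(C\delta)$.
\item[(c)] For $e=vv'$, let $\mathcal N_e$ be the network with edge set $S_e$ in which $A_v$ and $A_{v'}$ are contracted to two terminals. Every edge of $\mathcal N_e$ lies on a simple path between the terminals, and no single edge separates them.
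\item[(d)] The minimum $\kappa_e$ of $\sum_{S_e}|dh|^p$, over functions $h$ on $\mathcal N_e$ with terminal values $0$ and $1$, satisfies $0<\kappa_e\le C\delta^{p-\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjacent vertices of $G'$ lie over points at distance at most $L^2\delta$. By (G3), the vertices over $B(v,\tau)$ are connected to each other through vertices over $B(v,\tau+L^2\delta)$. This gives $A_v^\circ$.

Let $A_v^1$ be the component of the set of vertices over $B(v,1/3)$ that contains those over $B(v,1/4)$. Each component of $V'\setminus\bigcup_vA_v^1$ lies over the middle half of an edge $e=vv'$, and is adjacent only to $A_v^1$, to $A_{v'}^1$, or to both. In the first two cases, add it to the set to which it is adjacent. This defines the sets $A_v$. In the third case, put it in $M_e$. Then (a) and (b) hold. Applying the first paragraph with $\tau=3/5$ at both ends of $e$ shows that $M_e$ contains the vertices lying over points near the midpoint of $e$. In particular it is nonempty.

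Add to $\mathcal N_e$ an edge between the terminals. The result has no cut vertex, because $G'$ has none and every component of $M_e$ is adjacent to both terminals. So every edge lies on a cycle with the added one. By (G4), each edge of $S_e$ also lies on a cycle of $G'$ that meets no other $S_{e'}$. This proves (c).

For (d), use the function of $\pi(x)$ that equals $0$ and $1$ on the outer thirds of $e$ and is affine in between. It satisfies $|dh|\le C\delta$, and $S_e$ has at most $C\delta^{-\alpha}$ edges.
\end{proof}

\section{Refinement of conjugate pairs}

A \emph{flow} $T$ on a finite graph is an antisymmetric function on oriented edges. Its divergence at $x$ is the total outflow from $x$. A \emph{circulation} is a flow with zero divergence. A flow is \emph{acyclic} if there is no directed cycle along which it is positive. For a function $u$ on the vertices, we write $du(x,y)=u(y)-u(x)$. Summation by parts reads $\sum T\,du=-\sum u\dv T$, where the first sum is over unoriented edges.

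\begin{definition}
The pair $(u,T)$ is \emph{conjugate} if $T\,du>0$ on every edge. It is \emph{$K$-regular} if, in addition, $|du(e)|\le K|du(e')|$ and $|T(e)|\le K|T(e')|$ whenever $e$ and $e'$ share a vertex. The \emph{mass} and the \emph{density} of an edge are
\[
m=T\,du,\qquad w=\frac{m}{|du|^p}=\frac{|T|}{|du|^{p-1}}.
\]
\end{definition}

Duality enters through the next lemma.

\begin{lemma}\label{lem:duality}
On $\mathcal N_e$ there is a conjugate pair $(h,J)$, where $h$ has terminal values $0$ and $1$ and $J$ is a unit flow between the terminals, such that
\[
|J|\ge\frac{|dh|^{p-1}}{2\kappa_e},\qquad |dh|\le(2\kappa_e)^{1/p},\qquad |J|\le1,\qquad 0\le h\le1.
\]
\end{lemma}

\begin{proof}
Let $h_0$ be the minimizer defining $\kappa_e$, and put $J_0=\kappa_e^{-1}|dh_0|^{p-1}\operatorname{sgn}dh_0$. By the Euler--Lagrange equation, $J_0$ has no divergence off the terminals. Since $\sum J_0\,dh_0=1$, it is a unit flow. (The functions $|dh_0|$ and $|J_0|$ are extremal for the dual moduli of paths and of cuts \cite{ACFP}.)

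Put $c_0=J_0/dh_0$ where $dh_0\ne0$, and $c_0=1$ elsewhere. For positive conductances $c$, let $h_c$ be the usual linear harmonic function with terminal values $0,1$, and let $J_c$ be its current, normalized to a unit flow. For $c=c_0$ these are $h_0$ and $J_0$.

For each edge $f$, the number $dh_c(f)$ is a rational function of $c$. It is not identically zero: take a simple path between the terminals through $f$, and let all other conductances tend to zero. So there are $c$ arbitrarily close to $c_0$ for which $dh_c$ vanishes nowhere. Take such a $c$ close to $c_0$, and put $J=J_c$ and $h=(1-\tau)h_0+\tau h_c$, with $\tau>0$ small.

This pair is conjugate. The first inequality holds by continuity where $dh_0\ne0$, and because $\tau$ is small where $dh_0=0$. The second follows from the first and $\sum J\,dh=1$. Finally, $J$ is acyclic, so it is a convex combination of directed paths between the terminals. This gives the last two inequalities.
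\end{proof}

Let $\mathcal Z$ be a family of cycles. A member of $\mathcal Z$ is \emph{linked} to an edge $f$ if it begins a sequence of members of $\mathcal Z$ in which consecutive cycles share an edge and the last one contains $f$.

\begin{lemma}\label{lem:spread}
For every $N$ there is $H$ with the following property. Let $F$ be an acyclic flow on a graph with at most $N$ edges, and let $a>0$. Let $\mathcal Z$ be a family of cycles, each linked to an edge where $|F|\ge a$. Then there is an acyclic flow $F'$ with the same divergence, such that $|F'-F|\le a/4$ everywhere, $|F'|\ge a/H$ on the cycles of $\mathcal Z$, and $|F'|\le2|F|$ on all other edges.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon=\varepsilon(N)$. We modify $F$ repeatedly, keeping a threshold $\tau$ that initially equals $a$. An edge is \emph{live} if $|F|\ge\tau$ on it, and \emph{dead} otherwise. Live edges are oriented by $F$. One pass goes as follows.

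First multiply $\tau$ by $\varepsilon^2$, at most $N$ times, until all dead edges satisfy $|F|<\varepsilon^2\tau$. If all edges of the cycles of $\mathcal Z$ are live, stop. Otherwise, by the linking hypothesis, some $\zeta\in\mathcal Z$ has both live and dead edges. Choose a minimal nonempty set $D$ of dead edges of $\zeta$ that can be completed to a cycle $Z$ by live edges.

We claim that one of the two orientations of $Z$ orients $D$ so that $D$ and the live edges contain no directed cycle. If not, let $Z_+$ and $Z_-$ be directed cycles for the two orientations, regarded as unit circulations. Both meet $D$, since $F$ is acyclic. By minimality, both contain $D$. Thus $Z_++Z_-$ is a circulation that is supported on live edges and follows their orientations. It is nonzero, since $D$ contains no cycle. This contradicts the acyclicity of $F$.

Add to $F$ the circulation of size $\varepsilon\tau$ along $Z$, in that orientation. Every directed cycle of the new flow contains an edge where $|F|<\varepsilon^2\tau$. It can therefore be removed by subtracting a circulation of size less than $\varepsilon^2\tau$. This makes the flow vanish on one more edge and increases $|F|$ nowhere. After at most $N$ removals the flow is acyclic, and $|F|\ge\varepsilon\tau/2$ on $D$ and on the live edges. Replace $\tau$ by $\varepsilon\tau/2$.

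Each pass enlarges the set of live edges, so there are at most $N$ passes. Each changes $F$ by at most $2\varepsilon a$. On an edge outside the cycles of $\mathcal Z$, a pass increases $|F|$ only if the edge is live, and then by a factor at most $1+\varepsilon$. The lemma follows.
\end{proof}

In the setting of Lemma \ref{lem:decomposition}, fix for each vertex $v$ of $G$ an edge $e_v$ at $v$ and a \emph{root} $o_v\in A_v^\circ$. The \emph{parent} of an edge of $S_e$ is $e$, and the parent of an edge inside $A_v$ is $e_v$. Fix $0<t<1/(p-1)$, and put
\[
\beta=1-t(p-1)>0,\qquad W=mw^t=|T|^{1+t}|du|^\beta.
\]
The following is the inductive step. Its essential feature is that the constant $K$ does not grow. Primes denote quantities on $G'$.

\begin{theorem}\label{thm:refine}
For every sufficiently large $b$ there is $\delta\in(0,1/2)$ such that the following holds for all sufficiently large $K$, uniformly in $s$. Let $(u,T)$ be a $K$-regular pair on $G$, and let an arbitrary set of edges of $G$ be marked. Put $\rho_v=K^{-b}\min_{e\ni v}|du(e)|$. Then there is a $K$-regular pair $(u',T')$ on $G'$ with these properties.
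\begin{enumerate}
\item[(R1)] The flow $T'$ has no divergence off the roots. For $e=vv'$, it carries the total flux $T(v,v')$ from $A_v$ to $A_{v'}$ through $S_e$, and its outflow from $A_v$ has the same sign on all edges of $S_e$ meeting $A_v$.
\item[(R2)] We have $u'(o_v)=u(v)$, $|u'-u(v)|\le\rho_v$ on $A_v$, and $|du'|\le K\rho_v$ on edges meeting $A_v$. On $M_{vv'}$, the values of $u'$ lie between $u(v)$ and $u(v')$.
\item[(R3)] If $e$ is the parent of $f$, then
\[
K^{-2}\le\frac{|T'(f)|}{|T(e)|}\le K^2,\qquad K^{-b-2}\le\frac{|du'(f)|}{|du(e)|}\le1-K^{-1}.
\]
\item[(R4)] If $e$ is unmarked, then $w'(f)\ge w(e)$ for all its children $f$.
\item[(R5)] If $e$ is marked, then the sum of $W'$ over its children is at most $(1-K^{-1})W(e)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $b(p-1)\ge2$ and $b\beta\ge2t+3$. Since $p>\alpha$, we can choose $\delta$ so small that, for all $e$,
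\begin{equation}\label{eq:delta}
(2\kappa_e)^{1/p}\le\frac1{12(b+1)},\qquad 4\cdot6^{p-1}\kappa_e\le1.
\end{equation}
We also require $L^3\delta$ to be small. Let $N=N(\delta)$ bound the number of vertices and edges in $A_v$ and the adjacent sets $S_e$ together.

The networks $\mathcal N_e$ have finitely many isomorphism types. Choose the pair $(h_e,J_e)$ of Lemma \ref{lem:duality} once for each type, with $h_e=0$ at the end of $e$ where $u$ is smaller. Then $|dh_e|,|J_e|\ge1/H$ for some $H=H(\delta)\ge2N$. We take $H$ large enough for Lemma \ref{lem:spread} as well. Choose $\eta=\eta(\delta,t)\in(0,1)$ with
\begin{equation}\label{eq:eta}
\Big(1-\frac1{2H}\Big)^t+2^{1+t}N\eta^\beta<1.
\end{equation}
The number $K$ will be large in terms of $N,H$ and $\eta$.

\smallskip
\textbf{Step 1: the flow.} On $S_e$ start with $F=|T(e)|J_e$. Fix $v$, and choose a spanning tree of $A_v$ that extends a spanning tree of $A_v^\circ$. Extend $F$ along this tree so that it has no divergence on $A_v\setminus\{o_v\}$. Let $\widehat A_v$ consist of the edges within graph distance $L$ of $A_v$. These sets are disjoint for different $v$, so we can modify $F$ on each of them separately. As long as the signs on the sets $S_e$ are unchanged, no directed cycle in $\widehat A_v$ uses an edge of any $S_e$, because $h_e$ increases along such edges. In particular, $F$ is acyclic on $\widehat A_v$.

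Put $\Lambda=K^{1/8}$ and $a_j=\Lambda^{-j}\max_{e\ni v}|T(e)|$. Thus $|T(e)|\ge a_8$ for all $e\ni v$. Call a cycle \emph{short} if it has length at most $L$ and contains a vertex of $A_v$. We apply Lemma \ref{lem:spread} in eight rounds, using $a=a_{j+1}$ in round $j$. For $j\le7$, the family $\mathcal Z$ consists of the short cycles that contain an edge where the current flow satisfies $|F|\ge a_j/2$. For $j=8$, it consists of all short cycles. In round $j$, the lemma is applied to the graph obtained from $\widehat A_v$ by deleting those $S_e$ for which $a_j>2^{10}|T(e)|$.

We must check that the cycles of $\mathcal Z$ avoid the deleted edges. Fix $e\ni v$, and let $U_j$ be the set of edges of $\widehat A_v$ within graph distance $(9-j)L$ of $S_e$. Initially $|F|\le|T(e)|$ on $U_0$. Indeed, the descendants of a tree edge in $U_0$ form a connected subset of $A_v\setminus A_v^\circ$. They therefore lie over $e$, and receive flux only from $S_e$. Now suppose that $S_e$ is deleted in round $j$, so that $j\le7$, and that $|F|\le2^{j-1}|T(e)|$ on $U_{j-1}$ before this round. This bound is less than $a_j/2$, so no cycle of $\mathcal Z$ has an edge in $U_j$. Hence $|F|\le2^j|T(e)|$ on $U_j$ after the round. The assertion follows by induction.

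The rounds in which $S_e$ is not deleted change $F$ by at most $2^{10}|T(e)|/\Lambda$ in total. So, for large $K$, the signs on $S_e$ never change, and
\begin{equation}\label{eq:slabflow}
\tfrac12|T(e)||J_e|\le|F|\le2|T(e)||J_e|\qquad\text{on }S_e.
\end{equation}
In particular $|F|\ge a_9$ on $S_e$. By (G4) and the connectedness of $A_v$, the linking hypothesis therefore holds in the last round.

Let $T'$ be the final flow. It satisfies (R1), it is acyclic on $A_v$, and
\begin{equation}\label{eq:coreflow}
a_9/H\le|T'|\le Ha_0\qquad\text{on all edges meeting }A_v.
\end{equation}
The bounds for $T'$ in (R3) follow from \eqref{eq:slabflow} and \eqref{eq:coreflow}.

It remains to compare adjacent edges. At a vertex of $M_e$, the ratio is at most $4H$. Let $f,f'$ share a vertex of $A_v$. Suppose first that $|T'(f)|\ge a_j$ for some $1\le j\le7$, and take the least such $j$. Then $|F(f)|\ge a_j/2$ before round $j$. By (G4), $|F(f')|\ge a_{j+1}/H$ after that round, and hence $|T'(f')|\ge a_{j+1}/(2H)$. Since $|T'(f)|\le Ha_{j-1}$, we get
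\[
|T'(f)|\le2H^2\Lambda^2|T'(f')|\le K|T'(f')|.
\]
If $|T'(f)|<a_7$, the same inequality follows from \eqref{eq:coreflow}.

\smallskip
\textbf{Step 2: the potential.} Let $e=vv'$ with $u(v)<u(v')$. Define $\phi_0:[0,1]\to(0,1]$ to be $1$ on $[1/3,2/3]$, to take the values $\rho_v/|du(e)|$ at $0$ and $\rho_{v'}/|du(e)|$ at $1$, and to have affine logarithm on the two outer thirds. Put $\phi=\phi_0/\int_0^1\phi_0$. Then
\[
\phi_0\le\phi\le3\phi_0,\qquad |(\log\phi)'|\le3(b+1)\log K.
\]
By \eqref{eq:delta}, $\phi$ varies by a factor at most $K^{1/2}$ over the range of $h_e$ on two adjacent edges. Let
\[
\Phi(\tau)=\int_0^\tau\phi\quad\text{if $e$ is unmarked},\qquad
\Phi(\tau)=\eta\int_0^\tau\phi+(1-\eta)1_{[1/2,1]}(\tau)\quad\text{if $e$ is marked}.
\]
Since $T'$ is acyclic on $A_v$, there is an injection $\iota:A_v\to\{1,\dots,N\}$ that increases along $T'$. Define
\[
u'=u(v)+|du(e)|\,\Phi\circ h_e\ \text{ on }M_e,\qquad
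u'=u(v)+\frac{\eta\rho_v}{2HN}\big(\iota-\iota(o_v)\big)\ \text{ on }A_v.
\]

On an edge of $S_e$ meeting $A_v$, the increment of $|du(e)|\,\Phi\circ h_e$ lies between $\eta\rho_v/H$ and $3K^{1/2}\rho_v$. The term containing $\iota$ changes it by a factor between $1/2$ and $2$. Thus $(u',T')$ is conjugate and (R2) holds. On all edges meeting $A_v$ we have
\[
\frac{\eta\rho_v}{2HN}\le|du'|\le6K^{1/2}\rho_v.
\]
At a vertex of $M_e$, the ratio of two increments is at most $4HK^{1/2}/\eta$. Hence the pair is $K$-regular for large $K$.

The lower bound for $du'$ in (R3) follows from $\phi\ge K^{-b-1}$ and the last display. Inside $A_v$ we have $|du'|\le\rho_v$. On $S_e$, for unmarked $e$, we have
\begin{equation}\label{eq:slabdrop}
|du'|\le6|du(e)||dh_e|\le|du(e)|/2.
\end{equation}
For marked $e$, we have $|du'|\le(1-\eta/2)|du(e)|$ on the edges joining $\{h_e<1/2\}$ to $\{h_e\ge1/2\}$, and $|du'|\le\eta|du(e)|$ on the rest of $S_e$. This completes (R3).

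\smallskip
\textbf{Step 3: the density.} Let $e$ be unmarked. On $S_e$, Lemma \ref{lem:duality}, \eqref{eq:slabflow} and \eqref{eq:slabdrop} give
\[
w'\ge \frac{w(e)}{4\cdot6^{p-1}\kappa_e}\ge w(e).
\]
On a child inside some $A_v$, we have $w'\ge K^{-2+b(p-1)}w(e)\ge w(e)$. This is (R4).

Let $e$ be marked. The edges joining $\{h_e<1/2\}$ to $\{h_e\ge1/2\}$ carry the total flux $|T(e)|$, all in the same direction. There are at least two of them, by Lemma \ref{lem:decomposition}(c). So each carries at most $(1-1/(2H))|T(e)|$. Hence $\sum_{S_e}W'$ is at most $W(e)$ times the left side of \eqref{eq:eta}. The remaining children contribute at most $2NK^{2(1+t)-b\beta}W(e)\le2NK^{-1}W(e)$. This proves (R5) for large $K$.
\end{proof}

\section{Proofs of main theorems}

Fix $p,q,t$. We may assume that $q<p$, since \eqref{eq:PI} becomes weaker as $q$ increases. Let $q'$ be the dual exponent of $q$. We choose $b$ large in terms of $X,p,q,t$, then $\delta$ as in Theorem \ref{thm:refine}, and finally $K$.

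Let $G_n,\pi_n$ be given by Lemma \ref{lem:graphs} at scale $s_n=\delta^n\diam X/L$. On $G_0$, take an injective function $u_0$, and let $T_0$ be a positive multiple of $du_0$ so large that all densities are at least $1$. This pair is $K$-regular for large $K$. Theorem \ref{thm:refine} now gives $K$-regular pairs $(u_n,T_n)$ for all $n$. The marked edges will be specified later; the next three lemmas hold for any choice. Constants implied by $\lesssim$ and $\approx$ may depend on all the parameters, but not on levels or points. The constants $C$ remain independent of $b,\delta$ and $K$.

For $x\in X$, let $e_n(x)$ be the first edge of $G_n$, in some fixed order, that contains $\pi_n(x)$. Let $r_n(x)$, $m_n(x)$ and $w_n(x)$ be the values of $|du_n|$, the mass and the density on this edge. By regularity, these functions change by bounded factors over distances $\lesssim s_n$. For $k\ge n$, the ancestor of $e_k(x)$ at level $n$ lies within $Cs_n$ of $x$. So (R3) gives, with $\vartheta=1-K^{-1}$,
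\begin{equation}\label{eq:decay}
r_k(x)\le K^C\vartheta^{k-n}r_n(x),\qquad r_{n+1}(x)\approx r_n(x),\qquad m_{n+1}(x)\approx m_n(x).
\end{equation}

Extend $u_n$ affinely over the edges, and compose with $\pi_n$ to regard it as a function on $X$. By (R2), $|u_{n+1}-u_n|\le K^Cr_n$. Hence $u_n$ converges uniformly to a continuous function $u$, and
\begin{equation}\label{eq:limit}
|u-u_n|\le K^Cr_n.
\end{equation}
Define
\[
\theta(x,y)=\inf\{\osc_\gamma u:\ \gamma\text{ is a curve from $x$ to $y$}\}.
\]

\begin{lemma}\label{lem:metric}
The function $\theta$ is a metric quasisymmetric to $d$, and $\theta(x,y)\approx r_n(x)$ whenever $d(x,y)\approx s_n$.
\end{lemma}

\begin{proof}
The triangle inequality is clear. The upper bound follows from (A1), regularity and \eqref{eq:limit}.

If $\pi_n(z)$ is a vertex $v$, then $e_{n+1}(z)$ lies inside $A_v$. By (R2) and \eqref{eq:limit} at level $n+1$,
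\[
|u(z)-u_n(v)|\le K^C\rho_v\le\tfrac14\min_{e\ni v}|du_n(e)|,
\]
provided that $b\ge C+1$. Now let $d(x,y)\ge3Ls_n$, and let $\gamma$ join $x$ to $y$. The set $\pi_n(\gamma)$ contains an arc from $\pi_n(x)$ to $\pi_n(y)$. By (G1), this arc passes through at least two vertices. Apply the last display at the first two. This gives $\osc_\gamma u\gtrsim r_n(x)$. By \eqref{eq:decay}, the lower bound follows whenever $d(x,y)\approx s_n$.

Suppose that $d(x,y)\approx s_k$ and $d(x,z)\approx s_n$. By \eqref{eq:decay}, the ratio $\theta(x,y)/\theta(x,z)$ is $\lesssim\vartheta^{k-n}$ if $k\ge n$, and is bounded in terms of $n-k$ otherwise. This is quasisymmetry.
\end{proof}

\begin{lemma}\label{lem:measure}
There is a finite doubling measure $\mu$ on $X$ with $\mu(B_d(x,s_n))\approx m_n(x)$. Consequently, $\Theta(x,r)\approx w_n(x)$ whenever $r\approx r_n(x)$.
\end{lemma}

\begin{proof}
Let $\mu_n$ place half of the mass of each edge of $G_n$ at each of its ends. We claim that $\mu_{n+1}$ is obtained from $\mu_n$ by moving mass a distance at most $Cs_n$.

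Use the notation of Theorem \ref{thm:refine} for this step. For $v\in e$, put
\[
\varepsilon_{v,e}=-\sum_{x\in A_v}(u'(x)-u(v))\dv(T'|_{S_e})(x).
\]
By (R1) and (R2), $|\varepsilon_{v,e}|\le\rho_v|T(e)|\le m(e)/2$. Since $u'(o_v)=u(v)$, summation by parts gives
\[
\sum_{f\in S_e}m'(f)=\sum_{v\in e}\big(\tfrac12m(e)+\varepsilon_{v,e}\big),\qquad
\sum_{f\text{ inside }A_v}m'(f)=-\sum_{e\ni v}\varepsilon_{v,e}.
\]
So $v$ can send the mass $\frac12m(e)+\varepsilon_{v,e}$ to each adjacent $S_e$, and the remainder to $A_v$. This proves the claim.

Thus $\mu_n$ converges weakly to a measure $\mu$, which is obtained from $\mu_n$ by moving mass at most $Cs_n$. This gives $\mu(B_d(x,s_n))\lesssim m_n(x)\lesssim\mu(B_d(x,Cs_n))$. The lemma now follows from \eqref{eq:decay}, Lemma \ref{lem:metric} and the identity $m_n=w_nr_n^p$.
\end{proof}

By (G2), the set $\{x:e_n(x)=e\}$ contains a ball of radius $s_n/(3L)$, centered over the midpoint of $e$. Hence
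\begin{equation}\label{eq:edgemass}
\mu(\{x:e_n(x)=e\})\approx m(e)\qquad\text{for every edge $e$ of $G_n$}.
\end{equation}

\begin{lemma}\label{lem:PI}
The space $(X,\theta,\mu)$ supports a $q$-Poincar\'e inequality.
\end{lemma}

\begin{proof}
\textbf{Step 1: lifting flows.} Any flow on $G_n$ can be written as $F=\varphi T_n$, where $\varphi$ is a function on unoriented edges. Let $\osc_v\varphi$ be its oscillation over the edges at $v$, and put
\[
\Delta(\varphi)=\Big(\sum_v(\osc_v\varphi)^{q'}m(e_v)\Big)^{1/q'}.
\]

We define a lift $F'=\varphi'T_{n+1}$. First multiply $T_{n+1}$, on each edge, by the value of $\varphi$ on its parent. The result has no divergence on the sets $M_e$. Its total absolute divergence on $A_v\setminus\{o_v\}$ is at most $\osc_v\varphi\sum_{e\ni v}|T_n(e)|$. Cancel this divergence by a flow to $o_v$ along a spanning tree of $A_v$. The resulting flow $F'$ has no divergence off the roots, and $\dv F'(o_v)=\dv F(v)$ by (R1). By (R3),
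\begin{equation}\label{eq:lift}
\varphi'=\varphi(e)\ \text{ on }S_e,\qquad |\varphi'-\varphi(e_v)|\le K^4\osc_v\varphi\ \text{ inside }A_v.
\end{equation}

Thus $\osc_x\varphi'$ vanishes on the sets $M_e$, and is at most $3K^4\osc_v\varphi$ on $A_v$. By (R2) and (R3), an edge meeting $A_v$ has mass at most $K^{4-b}m(e_v)$. If $b\ge5q'+5$ and $K$ is large, we conclude that
\begin{equation}\label{eq:contraction}
\Delta(\varphi')\le\tfrac12\Delta(\varphi).
\end{equation}
The parent of $e_{n+1}(x)$ is at bounded graph distance from $e_n(x)$. So \eqref{eq:lift} and \eqref{eq:edgemass} also give
\begin{equation}\label{eq:increment}
\|\varphi'\circ e_{n+1}-\varphi\circ e_n\|_{L^{q'}(\mu)}\lesssim\Delta(\varphi).
\end{equation}

\textbf{Step 2: an estimate for one edge.} For a vertex $v$ of $G_n$, the successive roots $v,o_v,o_{o_v},\dots$ converge to a point $z_v$ within $Cs_n$ of $v$. Fix an edge $e=vv'$ of $G_n$. Let $\varphi_n$ be its indicator function, and let $F_k=\varphi_kT_k$, $k\ge n$, be the successive lifts. They are supported within $Cs_n$ of $v$. By \eqref{eq:contraction}, \eqref{eq:increment} and \eqref{eq:edgemass},
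\[
\sum_{G_k}|\varphi_k|^{q'}m\lesssim m(e)\qquad\text{for all }k\ge n.
\]

Let $f$ be $\theta$-Lipschitz, and let $g(x)=\lim_{r\to0}\LIP[f](B_\theta(x,r))$, where $\LIP[f](B)$ is the $\theta$-Lipschitz constant of $f$ on $B$. By summation by parts and H\"older's inequality,
\[
|T_n(e)||f(z_v)-f(z_{v'})|=\lim_{k\to\infty}\Big|\sum F_k\,df\Big|
\lesssim m(e)^{1/q'}\limsup_{k\to\infty}\Big(\sum_{F_k\ne0}\Big|\frac{df}{du_k}\Big|^qm\Big)^{1/q}.
\]
By Lemma \ref{lem:metric}, on the edge $e_k(x)$ we have $|df/du_k|\lesssim\LIP[f](B_d(x,2Ls_k))$. So \eqref{eq:edgemass} and dominated convergence yield
\begin{equation}\label{eq:edgePI}
|f(z_v)-f(z_{v'})|\lesssim|du_n(e)|\Big(\fint_{B_d(v,Cs_n)}g^q\,d\mu\Big)^{1/q}.
\end{equation}

\textbf{Step 3: summing over scales.} Let $v_k(x)$ be an end of $e_k(x)$. Then $z_{v_k(x)}\to x$. The root of $v_k(x)$ has the same limit point as $v_k(x)$, and it is at bounded graph distance from $v_{k+1}(x)$ in $G_{k+1}$. Let $B=B_d(y,s_n)$. By \eqref{eq:edgePI} and \eqref{eq:decay}, there is a constant $A$ such that, for all $x\in B$,
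\[
|f(x)-f(z_{v_n(y)})|\lesssim r_n(y)\sum_{k\ge n}\vartheta^{k-n}\Big(\fint_{B_d(x,As_k)}g^q\,d\mu\Big)^{1/q}.
\]
Average over $B$, and use Jensen's inequality, Fubini's theorem and doubling. This gives
\[
\fint_B|f-f_B|\,d\mu\lesssim r_n(y)\Big(\fint_{(A+1)B}g^q\,d\mu\Big)^{1/q}.
\]
By Lemma \ref{lem:metric} and doubling, \eqref{eq:PI} follows for $\theta$-balls and for this $g$.

Finally, we use the density of Lipschitz functions in energy \cite{EB1}. In a complete separable metric space with a finite measure, every $f\in N^{1,q}$ is an $L^q$-limit of Lipschitz functions whose associated functions $g$ converge in $L^q$ to the minimal $q$-weak upper gradient of $f$. Hence \eqref{eq:PI} holds for all upper gradients.
\end{proof}

A complete space with a doubling measure and a Poincar\'e inequality is quasiconvex \cite{Che}. So $\theta$ is bi-Lipschitz equivalent to its length metric, which is geodesic. All other conclusions of our theorems are bi-Lipschitz invariant, and it suffices to prove them for $\theta$.

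\begin{proof}[Proof of Theorem \ref{thm:main}]
At each level, mark the edges of density at least $K^2$. By (R3) for marked edges and (R4) for the others, all densities remain at least $1$. Lemma \ref{lem:measure} then gives the first half of \eqref{eq:density}.

Fix $0<r\le\diam_\theta X$. For each $x$, the first $n$ with $r_n(x)\le r$ satisfies $r_n(x)\approx r$. Hence
\begin{equation}\label{eq:moment}
\int_X\Theta(x,r)^t\,d\mu\lesssim\sum_{f:\,|du(f)|\approx r}W(f).
\end{equation}
Here $f$ runs over the edges of all levels, and $du(f)$ is the increment at the level of $f$.

Assign to $f$ its most recent unmarked proper ancestor $e$. If there is none, assign to it its ancestor at level $0$, which may be $f$ itself. In either case $W(e)\lesssim m(e)$. All generations strictly between $e$ and $f$ are marked. So, by (R3) and (R5), the sum of $W(f)$ over the edges assigned to $e$ that lie $j$ generations below it is $\lesssim\vartheta^jm(e)$. If one of these edges occurs in \eqref{eq:moment}, then
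\[
r\lesssim|du(e)|\lesssim K^{(b+2)j}r.
\]
By \eqref{eq:decay}, for each $x$ the number of levels $n$ with $r_n(x)$ in this range is $\lesssim j+1$. By \eqref{eq:edgemass}, the total mass of all such edges $e$ is therefore $\lesssim j+1$. Thus the right side of \eqref{eq:moment} is $\lesssim\sum_j(j+1)\vartheta^j$, uniformly in $r$. This proves \eqref{eq:density}.

The lower bound on $\Theta$ shows that the Hausdorff dimension is at most $p$. By the integral bound and the Borel--Cantelli lemma, for almost every $x$ we have $\Theta(x,2^{-k})\le k^{2/t}$ for all large $k$. By the mass distribution principle, the dimension is at least $p$. Finally, a proper quasiconvex space with a doubling measure, a $p$-Poincar\'e inequality and the bound $\mu(B(x,r))\gtrsim r^p$ satisfies the Loewner estimate for $\Mod_p$ \cite[Theorem 5.7]{HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
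Mark no edges. By (R4) and regularity, $w_k(x)\gtrsim w_n(x)$ for all $k\ge n$. By Lemma \ref{lem:measure}, this gives \eqref{eq:homogeneous}, and the bound on the Assouad dimension follows by comparing volumes.

The remaining assertions hold for any marking. By definition of $\theta$, the function $u$ is $1$-Lipschitz. Let $I$ be an interval of length $r$. Two points joined by an $r$-chain in $u^{-1}(I)$ are joined by a curve on which $u$ oscillates by at most $5r$. So they are at distance at most $5r$. This says that $u$ is \emph{Lipschitz light}. By \cite{CK1}, a compact metric space with a Lipschitz light map to $\R$ embeds bi-Lipschitzly in $L^1$.

The definition of $\theta$ also shows that the metric speed of every Lipschitz curve satisfies $|\gamma'|=|(u\circ\gamma)'|$ almost everywhere. By quasiconvexity, Lipschitz curve fragments extend to Lipschitz curves, so the same holds for fragments. Suppose that $(U,\chi)$ is a chart of positive measure and of dimension at least two. Choose $\xi$ in the essential range of the differential $Du$ on $U$, and a cone of small aperture $\varepsilon$ around a direction orthogonal to $\xi$. By \cite[Section 9]{Bate}, the measure $\mu|_U$ has an Alberti representation in the $\chi$-direction of this cone. In particular, some fragment in that direction meets $\{|Du-\xi|<\varepsilon\}$ in a set of positive length. There $|(u\circ\gamma)'|=O(\varepsilon)|\gamma'|$, which is a contradiction. Thus the analytic dimension is one.
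\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
These spaces are compact, doubling and locally self-similar, and have topological dimension one. For compact locally self-similar spaces, the Nagata dimension equals the topological dimension \cite{BL}. This gives (A3). Conditions (A1) and (A2) are elementary for the carpet and the sponge. They hold for every connected hyperbolic group boundary without local cut points \cite{Mac}. So Theorem \ref{thm:main} applies when $p>\Cdim X$.

Conversely, a compact, connected, locally connected, quasiself-similar space has no quasisymmetric image of Hausdorff dimension less than $\Cdim X$ \cite{EB2}. This excludes $p<\Cdim X$.
\end{proof}

\noindent\textbf{Questions:} Our results do not decide the case $p=\Cdim X$, since $\delta$ and $K$ degenerate as $p$ decreases to this value. The proof also does not reach $q=1$, because \eqref{eq:contraction} uses the small mass of the sets $A_v$, which is of no help in the supremum norm. Can one take $q=1$ while keeping \eqref{eq:density} or \eqref{eq:homogeneous}? Finally, does Theorem \ref{thm:main} hold without (A3)? In higher topological dimension the level sets of $u$ contain continua, so distances can no longer be recovered from the oscillation of $u$ alone.

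\end{document}
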